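\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
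\newcommand{\fm}{\mathfrak m}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bc}{\mathbf c}
\newcommand{\ve}{\varepsilon}
\newcommand{\dsp}{\,d_{\mathrm{spec}}}

\begin{document}

\title[Non-vanishing in large rank]{Long mollifiers and non-vanishing of almost all\\ automorphic $L$-functions in large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the proportion of level one Hecke--Maass cusp forms on $\GL(n)$ with non-zero central $L$-value tends to $1$ as $n\to\infty$. The forms are ordered by eigenvalue and counted without weights. The proof uses mollifiers whose length is an arbitrarily large power of the conductor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A central $L$-value is expected to vanish only when the functional equation or some arithmetic structure forces it to. Following Duke \cite{Du} and Iwaniec--Sarnak \cite{IS}, this has been confirmed for a positive proportion of the members of many families (see, for example, \cite{KMV,So}). Huang, Liu and Xu \cite{HLX} reached the Hecke--Maass forms for $SL(3,\Z)$, counted with harmonic weights, and Wang and Wang \cite{WW} have studied $\GL(3)$ in the level aspect. For general $n$, Tsuzuki \cite{Ts} found forms of large level with non-zero central value. The mollifiers used in such work are shorter than the conductor, and this keeps the proportion away from its expected value. In this paper we remove the restriction on the length when the rank is large, and obtain a proportion tending to $100\%$.

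To state the result, let $\cF(T)$ be the set of cuspidal automorphic representations $\pi$ of $\mathrm{PGL}_n(\A_\Q)$ that are spherical at every place and whose Langlands parameter $\mu_\pi=(\mu_1,\dots,\mu_n)$ satisfies $\|\mu_\pi\|\le T$. These correspond to the Hecke--Maass cusp forms for $SL(n,\Z)$ (the even ones if $n$ is even). Put $N(T)=|\cF(T)|$.

\begin{theorem}\label{main}
We have
\[
 \lim_{n\to\infty}\ \liminf_{T\to\infty}\ \frac{\#\{\pi\in\cF(T): L(\frac12,\pi)\ne0\}}{N(T)}=1 .
\]
\end{theorem}

\begin{remark}
We assume neither the Ramanujan conjecture nor the Riemann hypothesis. We also allow cusp forms on $\GL(r)$ to have Landau--Siegel zeros; dealing with them is what gives all large $T$ rather than a subsequence. Two of our inputs are recent preprints: the density estimate \eqref{density} of Pascadi--Thorner \cite{PT}, and the absence of Landau--Siegel zeros for Dirichlet $L$-functions \cite{OAI}. The latter is used once, at the start of \S\ref{caseIII}. Without it, the theorem holds with $T$ restricted to those values for which no real Dirichlet $L$-function of conductor at most $T^n$ vanishes on $[1-1/\log T^n,1]$. We obtain no explicit rate, and nothing for small $n$.
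\end{remark}

We now reduce the theorem to two propositions, proved in \S\ref{central} and \S\ref{weights} respectively. The normalizing factor is
\[
 \cN_\pi:=\operatorname{Res}_{s=1}L(s,\pi\times\tilde\pi).
\]

\begin{proposition}\label{harm}
Let $\ve>0$, $n\ge n_0(\ve)$ and $T\ge T_0(n,\ve)$. There is a set $\cF'\subset\cF(T)$ with $|\cF'|\ge(1-\ve)N(T)$ such that
\[
 \sum_{\pi\in\cF',\ L(1/2,\pi)=0}\frac1{\cN_\pi}\le\ve N(T).
\]
\end{proposition}

\begin{proposition}\label{tight}
For every $\ve>0$ there is $K_\ve$, independent of $n$, such that for $n\ge100$ and $T\ge T_0(n,\ve)$ at most $\ve N(T)$ members of $\cF(T)$ have $\cN_\pi>K_\ve$.
\end{proposition}

Apply Proposition \ref{harm} with $\ve/K_\ve$ in place of $\ve$, where $K_\ve\ge1$. Then at most $3\ve N(T)$ central values vanish, which proves Theorem \ref{main}.

The conductor in our family is about
\[
 C:=T^n .
\]
Hecke eigenvalues are essentially orthogonal up to the conductor; see Blomer \cite{Bl} and Assing--Blomer \cite{AB} for the level aspect. Beyond it orthogonality fails, because of the functional equations of twists (compare Iwaniec--Li \cite{IL}). In \S\ref{second} we show that this is the only obstruction for large $n$. At length $C^\theta$, only the diagonal survives if the coefficients do not correlate with cusp forms of rank $O(\theta)$ and conductor $T^{O(\theta)}$. This is not known for the M\"obius function with the required precision. In \S\ref{moll} we therefore perturb its values at primes so that the correlations vanish.

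Throughout, auxiliary parameters are fixed first, then $n$ is taken large, and then $T$. The constants in $\ll$ and $\asymp$, and the exponents in $T^{O(1)}$, may depend on $n$. The constants in $\lesssim$, and constants called $A$, $A'$ or $c_i$, do not. We write $o(1)$ for the limit $T\to\infty$, and $o_n(1)$ for a quantity that is arbitrarily small for large $n$ and $T\ge T_0(n)$. \emph{Negligible} means $O_j(T^{-j})$ for every $j$. Sums over $q$ run over prime powers $q=p^k$.

\section{Preliminaries}

\subsection{Cusp forms and their $L$-functions}
Let $\sigma$ be a unitary cuspidal representation of $\GL_r(\A_\Q)$, with conductor $N_\sigma$, analytic conductor $\mathfrak C_\sigma$ and infinitesimal character $(t_1,\dots,t_r)$. Write
\[
 \log L(s,\sigma)=\sum_q\frac{a_\sigma(q)}{kq^s},\qquad \fc(\sigma)=N_\sigma\prod_j(T+|t_j|).
\]
For $\pi\in\cF(T)$ and $r<n$, the function $L(s,\pi\times\sigma)$ is entire with analytic conductor $\ll\fc(\sigma)^n$. By \cite{LRS,MS},
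\begin{equation}\label{LRS}
 |a_\sigma(q)|\le rq^{1/2-1/(r^2+1)} .
\end{equation}
From \cite[\S3 and Appendix]{ST} we have the local inequality $|a_{\sigma\times\tilde\sigma'}(q)|^2\le a_{\sigma\times\tilde\sigma}(q)a_{\sigma'\times\tilde\sigma'}(q)$, which also applies to isobaric sums. For $0<\eta\le1$ we also have
\begin{equation}\label{mertens}
 \sum_q\frac{a_{\sigma\times\tilde\sigma}(q)\log p}{q^{1+\eta}}\le\frac1\eta+A(r\log\mathfrak C_\sigma+r^2),\qquad
 \sum_{\varrho}\frac{\eta^2}{|1+\eta-\varrho|^2}\lesssim_{r,r'}1+\eta\log\mathfrak C_\sigma\mathfrak C_{\sigma'},
\end{equation}
where $A$ is absolute and $\varrho$ runs over the zeros of $L(s,\sigma\times\tilde\sigma')$.

Give $\mathrm{PGL}_n(\Z)\backslash\mathrm{PGL}_n(\R)$ volume $1$, and let $\dsp\mu$ be the corresponding spherical Plancherel measure on the positive chamber. Let $\Omega$ be a compact subset of $\{x_1>\dots>x_n,\ \sum x_i=0,\ \|x\|<1\}$ with piecewise smooth boundary. By Matz--Templier \cite[Theorem 1.1]{MT}, the number of $\pi$ with $\mu_\pi\in iT\Omega$ is asymptotic to $\int_{iT\Omega}\dsp\mu\asymp T^{n(n+1)/2-1}$. Moreover, the average of $|a_\pi(q_1)\cdots a_\pi(q_j)|^2$ over these $\pi$ is its mean for the $p$-adic Plancherel measures, up to $O_j((q_1\cdots q_j)^{O(1)}T^{-1/2})$. By the Weyl law, these $\pi$ make up nearly all of $\cF(T)$ when $\Omega$ has nearly full measure. We put
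\[
 \E f=\frac1{N(T)}\sum_{\mu_\pi\in iT\Omega}\frac{f(\pi)}{\cN_\pi},\qquad \PP(\mathcal S)=\E 1_{\mathcal S}.
\]

\subsection{Hecke polynomials}
A \emph{Hecke polynomial} is an element of $\mathbb C[\fp_q]$, the tensor product over $p$ of rings of symmetric functions, where $\fp_{p^k}$ is the $k$-th power sum. It is a function of $\pi$ through $\fp_q(\pi)=a_\pi(q)$. It acts on functions of lattices through
\[
 \mathbf H_p(z):=\exp\sum_k\frac{\fp_{p^k}z^k}k=\sum_jT(p^j)z^j,\qquad T(m)f(\Lambda)=m^{-\frac{n-1}2}\sum_{[\Lambda:\Lambda']=m}f(\Lambda').
\]
The monomial $\fp_{q_1}\cdots\fp_{q_j}$ has \emph{degree} $q_1\cdots q_j$, and the \emph{length} of a polynomial is its largest degree. The conjugate $\bar\fp_q$ has degree $1/q$ and acts by the adjoint. Put $u_m=\log m/\log C$. For a series $D$ with homogeneous parts $D_m$, write
\[
 D(\alpha)=\sum_m D_me^{-\alpha u_m},\qquad D^*(\alpha)=\overline{D(-\bar\alpha)},\qquad D_\phi=\sum_m\phi(u_m)D_m .
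\]
Fix a smooth $\chi$ equal to $1$ for $u\le0$ and to $0$ for $u\ge\frac1{100}$, and put $D_{\le a}=D_{\chi(\cdot-a)}$. Then
\[
 D_{\le a}(\alpha)=\frac1{2\pi i}\int D(\alpha+z)\hat\chi_a(z)\frac{dz}z,\qquad \hat\chi_a(z)=-\int\chi'(u-a)e^{zu}du,
\]
on a vertical line far to the right. Finally, set
\[
 X[b]=\sum_q\frac{b(q)\fp_q}{k\sqrt q},\qquad \|b\|^2=\sum_q\frac{|b(q)|^2}{kq}.
\]
Thus $\exp X[a_\sigma](\alpha)$ takes the value $L(\frac12+\frac\alpha{\log C},\pi\times\sigma)$ at $\pi$.

Let $\|\cdot\|_j$ be the $L^j$ norm for which the $\fp_q/\sqrt k$ are independent standard complex Gaussians. Then $X[b]$ has variance $\|b\|^2$, and $\|\cdot\|_2$ is the Hall norm. So the Schur functions $s_\bl$, indexed by families of partitions $\bl=(\lambda(p))_p$, are orthonormal. Let $\|\cdot\|_\ST$ be the $L^2$ norm on $\prod_pSU(n)$.

Small primes are mollified by truncated exponentials, as in Harper \cite{Ha} and Radziwi\l\l--Soundararajan \cite{RS}. Suppose that $b$ is supported on $q\le Y$ and that
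\begin{equation}\label{bcond}
 \sum_q|b(q)|^2\frac{\log p}q\le A\log Y,\qquad A\ge1 .
\end{equation}
For $j\ge1$ let $X_j$ be the part of $X[b]$ with $2^{-j}<\log q/\log Y\le2^{1-j}$, and let $v_j$ be its variance. For a large parameter $B$ put
\[
 \Exp(zX[b])=\prod_j\sum_{i\le l_j}\frac{(zX_j)^i}{i!},\qquad l_j=\lceil B(v_j+j^2)\rceil .
\]

\begin{lemma}\label{short}
{\rm(i)} The length of $\Exp(zX[b])$ is at most $Y^{20AB}$. If $|z|\le J$ and $B\ge B_0(J)$, then
$\|e^{-zX[b]}\Exp(zX[b])-1\|_{10}\le e^{-B/4}$.

{\rm(ii)} Let $D$ be a series $\exp X[b_0]\prod_{i\le4}e^{-z_iX[b_i]}\Exp(z_iX[b_i])$ with $\|b_0\|\lesssim1$, a truncation of one, or a difference of two such expressions. Suppose that $|b_i(q)|\lesssim q^{1/2-2c_1}$ whenever $p^n$ is at most the length of $D$. Then $\|D\|_\ST\le\|D\|_2+o_n(1)$. Under the same bound, $\|X[b]\|_\ST\lesssim\|b\|+1$.
\end{lemma}

\begin{proof}
The length bound follows from $\sum2^{-j}v_j\le A$. The rest of (i) follows from independence, the Gaussian bound $\|e^{4J|X_j|}\|_{10}\le2e^{80J^2v_j}$, and
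\begin{equation}\label{taylor}
 \Big|e^{-w}\sum_{i\le l}\frac{w^i}{i!}-1\Big|\le e^{4|w|-l}.
\end{equation}

For (ii), let $D^{(d)}$ be the part of $D$ spanned by those $s_\bl$ with at most $n$ rows and $\prod p^{\lambda_n(p)}=d$. These are orthonormal for $\|\cdot\|_\ST$, so $\|D\|_\ST\le\sum_d\|D^{(d)}\|_2$. Let $D^{[d]}$ be obtained by replacing $\fp_q$ with $q^{c_1}\fp_q$ for all $q\mid d^\infty$. The degrees in $D^{(d)}$ are divisible by $d^n$, so $\|D^{(d)}\|_2\le d^{-c_1n}\|D^{[d]}\|_2$. The substitution increases the variances by $\lesssim\log d$ in total. The proof of (i) then gives $\|D^{[d]}\|_2\lesssim d^{A'}$, and the terms with $d\ge2$ contribute $o_n(1)$. The case of $X[b]$ is the same.
\end{proof}

\subsection{The Poincar\'e series}\label{poinc}
Let $V=\Q^n$, let $v$ be its first basis vector, and let $P\subset\GL_n$ be the stabilizer of $v$. Let $U_n$ be the upper unipotent group with its standard character $\psi$. A point $g\in\GL_n(\A)$ determines a lattice $\Lambda=V\cap g_f\hat\Z^n$ and a norm $|x|=\|g_\infty^{-1}x\|$.

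Let $y$ be a positive diagonal matrix with simple roots $y_1,\dots,y_{n-1}$. For tempered $\mu$, let $\cJ_\mu(y)$ be the regularized integral of $\varphi_\mu(y^{-1}uy)\bar\psi(u)$ over $U_n(\R)$, where $\varphi_\mu$ is the spherical function. It is a positive multiple of the squared modulus of the spherical Whittaker function. By Lapid--Mao \cite[\S4]{LM}, the Whittaker coefficient $W_\pi$ of the spherical unit vector $\phi_\pi\in\pi$ satisfies
\begin{equation}\label{LM}
 |W_\pi(y)|^2=\zeta(2)\cdots\zeta(n)\,\cJ_{\mu_\pi}(y)/\cN_\pi .
\end{equation}
Let $dm(y)$ be the measure giving the invariant inner product in the Kirillov model. By \cite[\S4]{LM} it can be normalized so that the first equality in
\begin{equation}\label{mass}
 \int\cJ_\mu\,dm=1,\qquad \int_{\mathcal Y}\cJ_\mu\,dm\ge\frac12\quad(\mu\in iT\Omega)
\end{equation}
holds for all tempered $\mu$. The inequality holds for a suitable box $\mathcal Y=\{y_i\asymp T\}$. Indeed, the simple root vectors act by $2\pi iy_i$, so the Casimir eigenvalue gives $\int y_i^2\cJ_\mu\,dm\ll T^2$. Stade's formula \cite{St} at $s=\frac12$ and $s=1$ gives $\int\prod y_i^{-(n-i)/2}\cJ_\mu\,dm\ll T^{-n(n-1)/4}$. Now apply Markov's inequality.

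Our test functions are
\begin{equation}\label{test}
 h(\mu)=\sum_{w\in S_n}h_0(w\mu-\mu_0),
\end{equation}
where $\mu_0$ is at bounded distance from $iT\Omega$ and $h_0$ lies in a bounded set of Paley--Wiener functions. Let $k_h$ be the bi-$O(n)$-invariant function on $\mathrm{PGL}_n(\R)$ with spherical transform $h$, multiplied by the indicator function of $\GL_n(\hat\Z)$. For $y\in\mathcal Y$ put
\begin{gather*}
 W_h(g)=\int_{U_n(\A)}k_h(y^{-1}ug)\bar\psi(u)\,du,\\
 F(g)=\sum_{\gamma\in U_n(\Q)\backslash P(\Q)}W_h(\gamma g),\qquad
 \mathcal P_h(g)=\frac12\sum_{\gamma\in P(\Q)\backslash\GL_n(\Q)}F(\gamma g).
\end{gather*}
The last sum runs over the non-zero vectors of $V$. The $\phi_\pi$-component of $\mathcal P_h$ is $h(\mu_\pi)\overline{W_\pi(y)}$. The Whittaker--Plancherel formula \cite[\S2.14]{BP} gives $\langle W_h,W_{h'}\rangle=\int h\bar h'\cJ_\mu(y)\dsp\mu$. We need three further facts, where $D$ is any Hecke polynomial.

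\begin{itemize}
\item[(F1)] If $F(g)\ne0$, then $\Lambda$ has a basis starting with $v$ whose Gram--Schmidt lengths are $\asymp T^{i-1}|v|$. In particular $DF$ vanishes unless $v\in\Lambda$. Right derivatives of $F$ of order $j$ are $\ll_jT^{O(1)+j}$.
\item[(F2)] The Whittaker coefficient of $DF$ is $DW_h$. The constant term of $DF$ along $\Hom(V/V',V')$ vanishes for every proper subspace $V'\ni v$.
\item[(F3)] For $\bl,\bl'$ with at most $n$ rows, $\langle s_\bl W_h,s_{\bl'}W_{h'}\rangle=1_{\bl=\bl'}\langle W_h,W_{h'}\rangle$. On the support of $s_\bl W_h$, the Gram--Schmidt lengths of $\Lambda$ along the standard flag are $\asymp T^{i-1}|v|/\prod_pp^{\lambda_{n+1-i}(p)}$.
\end{itemize}

Here (F1) holds because $k_h$ has bounded support and frequency $O(T)$. Fact (F2) is the usual Fourier theory of the mirabolic group, and (F3) is Shintani's formula \cite{Sh}.

\section{The mollifier}\label{moll}

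Fix $\theta\ge1$ and put $H=T^{3\theta}$. Let $\Pi_\theta$ be the set of cuspidal $\sigma$ of rank at most $2\theta$, with central character trivial on $\R_{>0}$, such that $N_\sigma\le H$ and $|t_j|\le H$. It contains the trivial character $1$, and $|\Pi_\theta|\le H^A$ by \cite{BTZ}. Constants in this section may depend on $\theta$.

\subsection{Zeros near the line $\Re s=1$}
For $\sigma\in\Pi_\theta$, let $\mathcal Z_\sigma$ be the multiset of pairs $(\sigma',\rho)$, where $\sigma'\in\Pi_\theta$ and $\rho=\beta+i\gamma$ is a zero of $L(s,\sigma\times\tilde\sigma')$ with $\beta>1-c_2$ and $|\gamma|\le H^3$. Here $c_2$ is so small that no trivial zero occurs. Put $\lambda_\rho=(1-\beta)\log H$. Brumley's zero-free region \cite{Br} and the log-free density estimate of \cite{BTZ}, made unconditional in \cite[Theorem 1.5]{PT}, give
\begin{equation}\label{density}
 \lambda_\rho\ge H^{-A},\qquad \#\{(\sigma',\rho)\in\mathcal Z_\sigma:\lambda_\rho\le\lambda\}\lesssim e^{A\lambda}.
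\end{equation}
A standard zero-free region is not known in this generality, so we use zero repulsion instead. The combination of two power sum inequalities in the next proof is due to Thorner \cite{Th}.

\begin{lemma}\label{repel}
Any two members $(\sigma',\rho)$ and $(\sigma'',\rho')$ of $\mathcal Z_\sigma$ satisfy $\lambda_{\rho'}\ge c_3\log(c_3/\lambda_\rho)$.
\end{lemma}

\begin{proof}
We may assume that $\lambda=\lambda_\rho$ is small. Twist $\sigma',\sigma''$ by imaginary powers of $|\det|$ to obtain $\sigma_1,\sigma_2$ for which the two zeros become real, and put $\Sigma=\sigma\boxplus\sigma_1$. For any of the Rankin--Selberg functions below and $j\ge2$, the Hadamard product gives
\begin{equation}\label{had}
 \sum_q\frac{a(q)\log p\,(\log q)^{j-1}}{(j-1)!\,q^s}=\sum_{\text{poles }\omega}(s-\omega)^{-j}-\sum_{\text{zeros }\varrho}(s-\varrho)^{-j}.
\end{equation}

Each of the at most four poles $\omega$ of $L(s,\Sigma\times\tilde\Sigma)$ can be matched with a zero at $\omega-1+\beta$. Let $\beta_1+it$ be an unmatched zero with $\beta_1\ge\frac12$ and $|t|\le4H^3$. Add \eqref{had} at $s=2$ and $s=2+it$. Since $a(q)\ge0$, the unmatched zeros satisfy
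\[
 \Re\sum_\varrho\big((2-\varrho)^{-2j}+(2+it-\varrho)^{-2j}\big)\lesssim j(1-\beta).
\]
By \cite[p.~173]{Mo}, for any summable sequence $z_i$ there is $j\le24\sum|z_i|/\max|z_i|$ with $\Re\sum z_i^j\ge\frac18\max|z_i|^j$. Hence $(2-\beta_1)^{-2j}\lesssim\lambda$ for some $j\lesssim\log H$, and so
\[
 (1-\beta_1)\log H\ge\lambda^*:=c_4\log(1/\lambda).
\]
By \eqref{density} we may assume $\lambda^*\le\frac12\log H$. This proves the lemma when $\sigma''\in\{\sigma,\sigma'\}$, since $\rho'$ then gives an unmatched zero.

Otherwise $L(s,\Sigma\times\tilde\sigma_2)$ is entire. Put $\lambda_1=1+\lambda_{\rho'}$, $\eta=\lambda_1/\log H$ and $z_\varrho=\eta/(1+\eta-\varrho)$. Its zeros satisfy $\sum|z_\varrho|^2\lesssim\lambda_1$ by \eqref{mertens}, and one of them has $|z_\varrho|\ge\frac12$. Tur\'an's theorem \cite[p.~94]{Mo} says that for at most $K$ complex numbers there is $j\in[K,2K]$ with $|\sum z_i^j|\ge(\max|z_i|/50)^j$. Apply it to those $z_\varrho$ of modulus at least $1/200$, with $K$ a large multiple of $\lambda_1$, and bound the others trivially. This gives $j\ge3$ with $\lambda_1\lesssim j\lesssim\lambda_1$ and $|\sum z_\varrho^j|\ge\frac12100^{-j}$. Cauchy--Schwarz on the left of \eqref{had} at $s=1+\eta$ now gives
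\[
 100^{-2j}\lesssim\big(j\lambda+\lambda_1(\lambda_1/\lambda^*)^{j-2}\big)\,\lambda_1,
\]
the two factors coming from $\Sigma\times\tilde\Sigma$ and $\sigma_2\times\tilde\sigma_2$. Thus $\lambda_1\gtrsim\log(1/\lambda)$.
\end{proof}

Call $(\sigma',\rho)\in\mathcal Z_\sigma$ \emph{exceptional} if $\lambda_\rho<c_0$, where $c_0$ is small. By the lemma, each $\mathcal Z_\sigma$ has at most one exceptional member, and then $(\sigma,\bar\rho)$ is exceptional for $\sigma'$. In that case put $d_\sigma=\lambda_\rho$ and $\delta_\sigma=(1-\beta)\log C$. Otherwise put $d_\sigma=c_0$ and $\delta_\sigma=\infty$.

Fix $y_0>0$. For $u\ge y_0$ consider the Hermitian matrix
\[
 \bG(u)_{\sigma\sigma'}=1_{\sigma=\sigma'}-\sum_{\rho:\,(\sigma',\rho)\in\mathcal Z_\sigma}C^{(\rho-1)u},
\]
and define $\bG_0(u)$ by keeping only the exceptional zeros. It has blocks of size at most $2$, with least eigenvalue $1-e^{-\delta_\sigma u}$. The other zeros in $\mathcal Z_\sigma$ have $\lambda_\rho\gtrsim\log(1/d_\sigma)$, and $u\log C/\log H\ge y_0n/3\theta$. So \eqref{density} and Schur's test give
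\begin{equation}\label{gram}
 \sum_{\sigma'}|(\bG-\bG_0)_{\sigma\sigma'}|=o_n(1)\,d_\sigma,\qquad
 \bG(u)\ge\tfrac14\operatorname{diag}\big(\min(1,\delta_\sigma u)\big)\ge\tfrac14\operatorname{diag}(d_\sigma).
\end{equation}

Write $\delta=\delta_1$. If $\delta<\infty$, then by uniqueness the exceptional member of $\mathcal Z_1$ is $(\tau,\beta)$ with $\tau\ne1$ self-dual and $\beta$ real. Put $f_1=\xi_1=1$. If $\delta<\infty$ and $K$ is even, put
\[
 f_K(q)=\big(1+q^{\beta-1}a_\tau(q)\big)\sum_{0\le j<K/2}q^{2j(\beta-1)},\qquad \xi_K(u)=1-e^{-K\delta u}.
\]

\subsection{The weights at primes}
For real $w\in C_c^\infty((0,\frac1{100}))$ with $\int w=1$, put
\[
 \Psi(\alpha)=1-\int w(u)e^{-\alpha u}du,\qquad \xi_w(u)=u\sum_{j\ge1}\frac{w^{*j}(u)}j .
\]
Then $\Psi(0)=0$, and $\Psi(\alpha)=\exp(-\int\xi_w(u)e^{-\alpha u}du/u)$ for large $\Re\alpha$.

\begin{lemma}\label{wlemma}
For $\ve'>0$ and $\kappa\ge\kappa_0(\ve')$ there is such a $w$ with
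\[
 \int_0^\infty|\xi_w(u)-1+e^{-\kappa u}|^2(u^{-1}+u^{-2})\,du<\ve' .
\]
\end{lemma}

\begin{proof}
Put $w_1=w-\kappa e^{-\kappa u}$, which has mean zero on $(0,\infty)$. For large $\kappa$ the tail $u>\frac1{100}$ is exponentially small, so we can make $\kappa\|e^{2u}w_1\|_{L^2}$ as small as we wish. Put $w_2=w_1-\kappa\int_u^\infty w_1$. Then $e^uw_2$ is small in $L^1$ and $L^2$, and
$\Psi(\alpha)=\frac\alpha{\alpha+\kappa}(1-\int w_2e^{-\alpha u}du)$. Hence $\xi_w-1+e^{-\kappa u}=u\sum_jw_2^{*j}/j$, and Young's inequality finishes the proof.
\end{proof}

The mollifier will be $\exp(-X[x])$, with $x$ given by the next lemma.

\begin{lemma}\label{xlemma}
Let $w$ be supported in $[2y_0,\frac1{100}]$. There is a function $x(q)\ll T^{O(1)}$, supported on $p>H$ and $C^{y_0}<q\le C^{\theta+2}$, with the following properties.

{\rm(i)} For $\sigma\in\Pi_\theta$, $\Re s\ge0$ and $|s|\le H$ we have, up to a negligible error,
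\[
 \sum_q\frac{x(q)a_\sigma(q)}{kq^{1+s}}=1_{\sigma=1}\int_0^{\theta+2}\xi^\flat(u)C^{-su}\frac{du}u ,
\]
where $\xi^\flat$ is bounded and equals $\xi_w$ on $[0,\theta+1]$.

{\rm(ii)} For $y_0\le a<b\le\theta$ we have, with an absolute constant,
\[
 \sum_{C^a<q\le C^b}\frac{|f_K(q)-x(q)|^2}{kq}\lesssim\int_a^b\frac{|\xi_w-\xi_K|^2+1_{K=1}e^{-2\delta u}}{\min(1,\delta u)}\frac{du}u+o_n(1).
\]
\end{lemma}

\begin{proof}
Take smooth functions $\omega\ge0$, each adapted to an interval of length $H^{-2}$ in $(y_0,\theta+2)$, with $\sum\omega\le1$ and with equality on $[y_0+H^{-2},\theta+1]$. For each $\omega$ put
\[
 \langle c,c'\rangle_\omega=\frac1{\log C}\sum_{q:\,p>H}\omega(u_q)\frac{\log p}qc(q)\overline{c'(q)} .
\]
To a vector $\bc(u)=(\bc_\sigma(u))_{\sigma\in\Pi_\theta}$ attach the function $c(q)=\sum_\sigma\bc_\sigma(u_q)a_\sigma(q)$. Let $\mathbf f$ be the vector giving $f_K$. Let $\mathcal V$ be the space of vectors of polynomials of degree at most $d_0$, where $d_0\to\infty$ sufficiently slowly with $T$.

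Apply the explicit formula, using \eqref{LRS} to remove the powers of primes $p\le H$. For $\bc,\bc'\in\mathcal V\cup\{\mathbf f\}$ this gives
\begin{equation}\label{explicit}
 \langle c,c'\rangle_\omega=\int\omega\,\bc^t\bG\bar\bc'\,du+O\big(H^AC^{-c_5y_0}\sup|\bc|\sup|\bc'|\big),
\end{equation}
the suprema being over the support of $\omega$. On $\mathcal V$ we have $\sup|\bc|^2\le H^3\int\omega|\bc|^2$. Since $n$ is large, \eqref{density} and \eqref{gram} imply
\[
 \langle c,c\rangle_\omega\ge\frac15\int\omega\sum_\sigma\min(1,\delta_\sigma u)|\bc_\sigma|^2du\qquad(\bc\in\mathcal V).
\]

The vector $\bG_0\mathbf f$ has entry $\xi_K$ at $\sigma=1$. Its other entries vanish, except for an entry $-e^{-\delta u}$ at $\tau$ when $K=1$. Consider the functional
\[
 \bc\mapsto\langle c,f_K\rangle_\omega-\int\omega\,\xi_w\bc_1\,du
\]
on $\mathcal V$. By \eqref{gram}, \eqref{explicit} and Cauchy--Schwarz, its squared norm is
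\[
 \lesssim\int\omega\Big(\frac{|\xi_w-\xi_K|^2+1_{K=1}e^{-2\delta u}}{\min(1,\delta u)}+o_n(1)\Big)du .
\]
Represent it as $\langle c,\bar\nu_\omega\rangle_\omega$ with $\nu_\omega$ of the same norm, and put $x(q)=\sum_\omega\omega(u_q)(f_K-\nu_\omega)(q)$ for $p>H$.

Then (ii) follows from $|\sum\omega\nu_\omega|^2\le\sum\omega|\nu_\omega|^2$. By construction, for every polynomial $g$ of degree at most $d_0$,
\[
 \frac1{\log C}\sum_{q:\,p>H}\omega(u_q)\frac{\log p}q(f_K-\nu_\omega)(q)a_\sigma(q)g(u_q)=1_{\sigma=1}\int\omega\,\xi_wg\,du .
\]
Taking for $g$ the Taylor polynomial of $C^{-su}/u$ gives (i) with $\xi^\flat=\xi_w\sum\omega$.
\end{proof}

The argument for \eqref{explicit} also gives the following. If $\bc$ is smooth, has bounded derivatives and is supported on $\{1,\tau\}$, then for $y_0\le a<b\lesssim1$,
\begin{equation}\label{pnt}
 \sum_{C^a<q\le C^b}\frac{|c(q)|^2}{kq}=\int_a^b\bc^t\bG_0\bar\bc\,\frac{du}u+o_n(1).
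\end{equation}

\section{The mollified second moment}\label{second}

Let $\theta\ge\frac12$ and $H=T^{3\theta}$. Let $f(q)=\sum_ia_{\tau_i}(q)q^{-s_i}$ be a possibly empty sum of $\lesssim1$ terms, where the $\tau_i$ are cuspidal, $\fc(\tau_i)\le T^A$ and $s_i\ll1/\log C$. Let $x$ be either $0$, in which case we put $\Psi=1$, or a function from Lemma \ref{xlemma}. For unitary cuspidal $\sigma$ put
\[
 \Phi_\sigma(s)=\Psi_\sigma(s)\prod_iL(1+s+s_i,\sigma\times\tau_i),\qquad
 \Psi_\sigma(s)=\begin{cases}\Psi((s+it)\log C),&\sigma=|\cdot|^{it},\\1,&\text{otherwise.}\end{cases}
\]
Call $(f,x)$ \emph{$\theta$-admissible} if $\Phi_\sigma$ has no pole in $|\Im s|\le T$ whenever $\fc(\sigma)\le T^{8\theta/7}$.

An \emph{admissible polynomial} is a sum of $T^{O(1)}$ terms $S\,\overline{S'}\,(\exp X[f-x])_\phi$. Here $(f,x)$ is $\theta$-admissible, and $\phi$ vanishes for $u\ge\theta$ and satisfies $\phi^{(j)}\ll_jT^{j/2}$ for $u\geq -1$. The factors $S,S'$ are arbitrary Hecke polynomials of length at most $C^{1/20}$ with coefficients $\ll T^{O(1)}$. For example, $S\overline{S'}$ itself is admissible.

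\begin{proposition}\label{sieve}
If $n$ is large in terms of $\theta$ and the constants above, then every admissible polynomial satisfies
\[
 \E|D|^2\lesssim\|D\|_\ST^2+o(1)
\]
with an absolute constant.
\end{proposition}

This rests on the following lemma, proved in \S\S\ref{fourier}--\ref{rpos}.

\begin{lemma}\label{key}
Let $D=S(\exp X[f-x])_\phi$ be as above, with $S$ of length at most $C^{1/10}$. If $\Lambda$ contains a vector $v'\notin\Q v$ with $|v'|\le|v|$, then $DF(g)$ is negligible.
\end{lemma}

\subsection{The diagonal term}\label{diag}
For $D,D'$ as in Lemma \ref{key}, expand $\langle D\mathcal P_h,D'\mathcal P_{h'}\rangle$ as an integral of a sum over $T^{O(1)}$ pairs of lattice vectors. If two vectors are not proportional, the lemma applies to the longer one. By (F2), the proportional pairs unfold to inner products of $DW_h$ with translates of $D'W_{h'}$ by rational scalars. These translations add or remove columns of height $n$. So (F3) gives, up to a negligible error,
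\[
 \langle D\mathcal P_h,D'\mathcal P_{h'}\rangle=\langle D,D'\rangle_\ST\int h\bar h'\cJ_\mu(y)\dsp\mu .
\]
Moving the factors $\overline{S'}$ across the inner product extends this to all admissible polynomials. Apply Bessel's inequality, insert \eqref{LM}, and integrate over $y\in\mathcal Y$ using \eqref{mass}. For boundedly many pairs $(h_j,D_j)$ we obtain
\begin{equation}\label{bessel}
 \sum_{\mu_\pi\in iT\Omega}\frac1{\cN_\pi}\Big|\sum_jh_j(\mu_\pi)D_j(\pi)\Big|^2\le2\int\Big\|\sum_jh_j(\mu)D_j\Big\|_\ST^2\dsp\mu+\text{negligible}.
\end{equation}
Take a single $h$ as in \eqref{test} with $\int|h_0|^2=1$, and choose $R_0$ with $\int_{\|\mu\|\le R_0}|h_0|^2\ge\frac12$. Integrating over $\mu_0$ within distance $R_0$ of $iT\Omega$ and using the Weyl law gives Proposition \ref{sieve}.

\subsection{The Fourier expansion}\label{fourier}
We now prove Lemma \ref{key}. Normalize $|v|=1$, assume $DF(g)\ne0$, and put $\theta'=\theta+\frac1{10}$. Write the successive minima of $\Lambda$ as $\fm_i=T^{i-1-d_i}$. The lattice $\Lambda$ contains a lattice as in (F1) with index at most $C^{\theta'}$. Hence $d_i\ge-o(1)$ and $\sum d_i\le\theta'n+o(1)$.

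Put $j_0=\lceil2\sqrt{\theta'n}\rceil$. The numbers $d_{2j-1}+d_{2j}$ cannot increase by more than $1$ at every step of $j_0\le j\le2j_0$, as their sum would be too large. So there is an even $k\in[2j_0,4j_0]$ with
\begin{equation}\label{gap}
 \fm_{k+1}\fm_{k+2}\ge T^3\fm_{k-1}\fm_k .
\end{equation}
Also $\fm_{k+1}>1$, since otherwise $\sum d_i\ge k^2/2$. Thus the span $V'$ of the first $k$ minima contains $v$ and $v'$.

Expand $DF$ in a Fourier series along $\Hom(V/V',V')\subset P$. The frequencies are maps $V'\to V/V'$ that are integral for the lattices induced by $\Lambda$. By (F1) and integration by parts, those of operator norm greater than $T^{1+o(1)}$ contribute negligibly. By \eqref{gap} these include all frequencies of rank at least $2$. The zero frequency contributes nothing, by (F2).

A frequency of rank one determines a flag $V^-\subset V'\subset V^+$ through its kernel and image. Expand its coefficient further along $\Hom(V/V^+,V^+/V')$, and continue until the flag is complete above $V'$. If $v\in V^-$, expand also along $\Hom(V'/V^-,V^-)\subset P$, and continue downwards until the kernel no longer contains $v$. At each step we discard zero frequencies and large frequencies as before.

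In this way $DF(g)$ is, up to a negligible error, a sum of $T^{O(1)}$ coefficients
\[
 \cB(DF)(g)=\int_{U(\Q)\backslash U(\A)}DF(ug)\overline{\psi_e(u)}\,du .
\]
Here $U$ is the unipotent radical attached to a flag $V_0\subset V_1\subset\dots\subset V_l=V$ passing through $V'$, with $v\in V_0$, $\dim V_i=r+1+i$ and $l=n-r-1$. The character $\psi_e$ is given by non-zero integral maps
\[
 e_i:V_i/V_{i-1}\to V_{i+1}/V_i,\qquad\|e_i\|\le T^{1+o(1)},\qquad e_0(v)\ne0,
\]
where $V_{-1}=0$. Coefficients of this kind also underlie the converse theorems of Cogdell and Piatetski-Shapiro \cite{CPS}.

Let $\Lambda_i\subset V_i/V_{i-1}$ be the graded pieces of $\Lambda$. For $i\ge1$ write $\cov(\Lambda_i)=T^{r+i-d_i'}$ for the covolume. Integrality of $e_i$ gives $d'_{i+1}\ge d_i'-o(1)$. The covolume of $\Lambda/(\Lambda\cap V')$ gives $\sum_{i\ge k-r}d'_i\le\theta'n+o(1)$. Hence $d_i'\le2\theta$ for $i\le k-r$, and so
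\begin{equation}\label{covol}
 \cov(\Lambda_0)\ll T^{r(r+1)/2+2\theta k}.
\end{equation}

\subsection{The terms with $r=0$}
Here $\cB(DF)$ is a translate of $DW_h$ by an element of $P(\Q)$. Let $s_\bl$ occur in $D$, and put $j=\lceil2n/3\rceil$. If $p>H$, then $|\lambda(p)|\le\theta'n/3\theta<j$, so $\lambda_j(p)=0$. If $p\le H$, then $x$ vanishes at the powers of $p$, and $\exp X[f]$ involves only partitions with $\lesssim1$ rows. The boxes in the remaining rows come from $S$. Therefore $\prod_pp^{\lambda_j(p)}\le T^{1/2}$.

By (F3), if the coefficient is non-zero, the Gram--Schmidt lengths of $\Lambda$ in positions $2,\dots,k$ of the flag are $\gg T^{1/2}$. This contradicts $v'\in V'\smallsetminus\Q v$ and $|v'|\le1$. So these terms vanish.

\subsection{The terms with $r\ge1$}\label{rpos}
Let $\xi$ be the primitive integral functional on $\Lambda_0$ proportional to $e_0$, and put $c=|\xi(v)|$. Then
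\[
 1\le c\le\|\xi\|\le T^{1+o(1)}/\cov(\Lambda_1)\le T^{2\theta}.
\]
Choose a rational splitting of the flag. After translating $g$ by $U(\A)$, we may assume that it splits $\Lambda$ and is orthogonal. Put $V_\circ=\ker\xi$, $\Lambda_\circ=\Lambda_0\cap V_\circ$ and $G_\circ=\GL(V_\circ)\cong\GL_r$. Let $G_\circ$ act trivially on $v$ and on the other summands. It lies in $P$ and preserves $(U,\psi_e)$, so $\cB F$ is left $G_\circ(\Q)$-invariant.

\smallskip
\emph{Step 1: the Hecke action.}
The Hecke operators commute with $\cB$. The sublattices of $\Lambda$ with given graded pieces $\Lambda_i'$ are translates of $\bigoplus\Lambda_i'$ by $U$. The sum of $\psi_e$ over them is their number if $e_i\Lambda_i\subset\Lambda'_{i+1}$ for all $i$, and is zero otherwise. Thus, for any $(U,\psi_e)$-equivariant function $F_1$ of lattices,
\begin{equation}\label{pieri}
 \mathbf H_p(z)F_1(\Lambda_0,\dots,\Lambda_l)=\sum_{\substack{[\Lambda_i:\Lambda_i']=p^{a_i}\\ e_i\Lambda_i\subset\Lambda_{i+1}'}}\ \prod_i\big(zp^{\frac{n+1}2-\dim V_i}\big)^{a_i}\,F_1(\Lambda'_0,\dots,\Lambda'_l).
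\end{equation}
Only lattices $\Lambda_0'$ containing $v$ matter. The factor $S$ replaces $\Lambda_0$ by sublattices of index at most $C^{1/10}$, and $c$ by a divisor. So we may assume $S=1$, at the cost of a factor $C^{1/10}$ in \eqref{covol}.

Suppose that $p\nmid c$. Then locally $\Lambda_0'=\Z_pv\oplus\Lambda_\circ'$ and $e_0\Lambda_0'=e_0\Lambda_0$. So \eqref{pieri} is the tensor product of the Hecke series of $G_\circ$ with an operator on $(\Lambda_1,\dots,\Lambda_l)$. Taking logarithms shows that the $p$-part of $\exp X[f-x]$ factors in the same way.

Suppose that $p\mid c$. Then $p\le H$, so the $p$-part is a product of $\lesssim1$ operators $\mathbf H_p$, one for each local root of each $\tau_i$. Every lattice $\Lambda_0'$ that occurs is a $G_\circ(\Q_p)$-translate of one of finitely many lattices $\Lambda^{(j)}$ with
\[
 \Lambda^{(j)}\cap V_\circ=\Lambda_\circ,\qquad \Z_pv\oplus\Lambda_\circ\subset\Lambda^{(j)}\subset c^{-1}(\Z_pv\oplus\Lambda_\circ).
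\]
Moreover $e_0\Lambda_0'$ depends only on $j$. Fix the orbit and the lattices $\Lambda_1',\dots,\Lambda_l'$ after each operator; over all primes there are $T^{O(1)}$ choices. What remains of each $\mathbf H_p$ is a Godement--Jacquet integral over $G_\circ(\Q_p)$ with Schwartz function $1[h\Lambda^{(j)}\subset\Lambda^{(i)}]$. This function is supported on $\operatorname{End}(\Lambda_\circ)$ and is constant modulo $c\operatorname{End}(\Lambda_\circ)$.

It follows that $\cB(DF)(g)$ is a sum of $T^{O(1)}$ terms, with coefficients $\ll T^{O(1)}$, of the form
\begin{equation}\label{term}
 \sum_m\phi(u_{mm'})\,(\Theta_mF^\circ)(1),\qquad F^\circ(h)=\cB F(hg').
\end{equation}
Here $g'$ has the same norm as $g$ and has graded pieces $\Lambda_i'$, where $\Lambda_0'$ is the chosen orbit representative. The integer $m'$ is the index of $\bigoplus_{i\ge1}\Lambda_i'$ in $\bigoplus_{i\ge1}\Lambda_i$. The operator $\Theta_m$ is right convolution by a measure on $G_\circ(\A_f)$, and it accounts for the sublattices of index $m$ in $\Lambda_0$.

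\smallskip
\emph{Step 2: the variable $m$ is large.}
Define $\xi'$ and $c'$ for $\Lambda_0'$ as we did $\xi$ and $c$, and put $\fc'=T^r\|\xi'\|$. If $F^\circ\ne0$, the maps $e_i$ are integral for $g'$. So $\cov(\Lambda_i')\le T^{i+o(1)}/\|\xi'\|$ for $i\ge1$. By (F1), $F$ is supported on lattices of covolume $\asymp T^{n(n-1)/2}$. Hence only $m\asymp Y$ contribute to \eqref{term}, where
\begin{equation}\label{long}
 Y=\frac{T^{n(n-1)/2}}{\cov(\Lambda_0)\prod_{i\ge1}\cov(\Lambda_i')}\ge\frac{T^{rn-r(r+1)-2\theta k-1}\|\xi'\|^{n-r-1}}{C^{1/10}}\ge(\fc')^{0.89n}.
\end{equation}
We used $1\le r<k\lesssim\sqrt{\theta n}$. We may insert a smooth cutoff to $m\asymp Y$, and we may assume $Y\ll C^\theta$. Then $\fc'\ll T^{\theta/0.89}$.

\smallskip
\emph{Step 3: the spectrum of $F^\circ$.}
The function $F^\circ$ is bounded and is supported where $|\det h|$ lies in a range of bounded ratio. So it lies in $L^2(G_\circ(\Q)\backslash G_\circ(\A))$, with Sobolev norms $\ll T^{O(1)}$. By \cite{MW}, each irreducible $\Sigma$ in the decomposition of this space is a subquotient of a representation induced from $\bigotimes\sigma_j|\det|^{a_j}$, with $\sigma_j$ unitary cuspidal and $|a_j|\le r/2$.

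The stabilizer of $\Lambda_0'$ in $G_\circ(\A_f)$ is the stabilizer of $\Lambda_\circ$ and of a class in $c'^{-1}\Lambda_\circ/\Lambda_\circ$. So $F^\circ$ is invariant under a conjugate of the newvector group of level $c'$. The existence of such fixed vectors in the induced representation does not depend on the $a_j$. By \cite{JPSS}, only those $\Sigma$ with $\prod N_{\sigma_j}\le c'$ occur.

At infinity, take an orthonormal basis of $V_\circ\otimes\R$ whose first $r-1$ members are orthogonal to $v$. The matrix units $E_{ij}$, extended by $E_{ij}v=0$, have operator norm $1$ if $j<r$ and $\|\xi'\|/c'$ if $j=r$. The coefficients of the Capelli determinant are central. They act on $\Sigma$ by the elementary symmetric functions $\mathsf e_j(t)$ of its infinitesimal character, and each of their monomials has at most one factor from the last column.

Apply high powers of these elements and use (F1). This shows that the part of $F^\circ$ outside the range $|\mathsf e_j(t)|\le T^{j+o(1)}\|\xi'\|/c'$ is negligible in every Sobolev norm. In that range, Landau's inequality for the Mahler measure gives $\prod(T+|t_j|)\le T^{r+o(1)}\|\xi'\|/c'$. So we may assume that
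\[
 \fc(\sigma_j)\le T^{o(1)}\fc'\le T^{8\theta/7}\quad\text{for all }j .
\]

\smallskip
\emph{Step 4: cancellation.}
By Sobolev's inequality, it suffices to show that the smoothed sum of the $\Theta_m$ has negligible operator norm on each remaining $\Sigma$.

Consider one of the Godement--Jacquet integrals at $p\mid c$. By \cite[\S3]{GJ}, it is the product of the local $L$-factors of the $\sigma_j|\det|^{a_j}$ and a polynomial. The Fourier transform of our Schwartz function is supported on $c^{-1}\operatorname{End}(\Lambda_\circ)$. So the local functional equation bounds the degree of the polynomial by $(r+1)\operatorname{ord}_pc$. Also, the Euler product formed from the products of the local roots of $\sigma_j$ and $\tau_i$ is $L(s,\sigma_j\times\tau_i)$ times polynomials of bounded degree at the ramified primes.

Hence, after replacing the $\sigma_j$ by their contragredients if necessary, Step 1 gives
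\[
 \sum_m\frac{\Sigma(\Theta_m)}{m^s}=R(s)\prod_j\Big\{\exp\Big(-\sum_q\frac{x(q)a_{\sigma_j}(q)\log p}{q^{1+s+a_j'}\log q}\Big)\prod_iL(1+s+a_j'+s_i,\sigma_j\times\tau_i)\Big\}.
\]
Here the $a_j'\ll1$ are real. The factor $R$ is a Dirichlet polynomial of length at most $T^{A'}$, whose coefficients are operators of norm $\ll T^{O(1)}$.

Apply Mellin inversion on a line far to the right. The transform of the cutoff is negligible for $|\Im s|>T^{2/3}$. By Lemma \ref{xlemma}(i) we may replace each expression in braces by $\Phi_{\sigma_j}(s+a_j')$; the change from $\xi^\flat$ to $\xi_w$ affects only $m\ge C^{\theta+1}$.

By admissibility we may move the part $|\Im s|\le T/2$ of the contour to $\Re s=-b$, for any fixed $b>0$. There $R$ and the $L$-functions contribute $T^{O(1)+A'b}$, after enlarging $A'$, and the $\Psi_{\sigma_j}$ contribute $T^{O(1)}C^{rb/100}$. By \eqref{long} we have $Y^{-b}\le C^{-0.89rb}$. Since $n$ is large, the integral is $\ll_bT^{O(1)}C^{-b/2}$, with the exponent $O(1)$ independent of $b$. This proves Lemma \ref{key}. \qed

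\section{The central values}\label{central}

In this section we prove Proposition \ref{harm}. It suffices to show that every sequence $T\to\infty$ has a subsequence along which
\begin{equation}\label{goal}
 \PP\big(L(\tfrac12,\pi)=0\big)\lesssim\ve
\end{equation}
for some $\Omega$ of nearly full measure, with an absolute constant. We use Proposition \ref{sieve} and Lemma \ref{short}(ii) together, without further comment, to bound $\E|D|^2$ by $\|D\|_2^2$.

\subsection{Detecting a central zero}
Let $f_K$ and $x$ be as in Lemma \ref{xlemma}, let $S$ have length at most $C^{1/100}$ and coefficients $\ll T^{O(1)}$, and put
\[
 \cL=\exp X[f_K],\qquad E=S\cL,\qquad M=\exp(-X[x]),\qquad Z=EM .
\]
The function $\cL(\alpha)$ is a product of entire $L$-functions, one of which is $L(\frac12+\frac\alpha{\log C},\pi)$.

The pair $(0,x)$ is $\theta$-admissible, and so is $(f_K,x)$. Indeed, order the factors of $\Phi_\sigma$ by their shifts $i(1-\beta)$, $0\le i<K$. Poles can occur only when $\sigma$ is a twist of $1$ or $\tau$ by a power of $|\det|$. The pole of the factor $i=0$ is cancelled by $\Psi$. A pole of a factor $i\ge1$ is cancelled by the zero of the factor $i-1$ coming from $L(\beta,\tau)=0$.

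\begin{lemma}\label{detect}
Suppose that $y_0\ge1/A$, that $\cL$ has conductor at most $C^A$, and that
\[
 \sum_{q\le C^a}\frac{|x(q)|^2}{kq}\le1.2\log a+A\quad(1\le a\le\theta),\qquad \|Z_{\le\theta-1}-1\|_2\lesssim\ve .
\]
If $\theta\ge\theta(A,\ve)$, then \eqref{goal} holds.
\end{lemma}

\begin{proof}
Constants $A'$ in this proof depend only on $A$ and $\ve$. For $1\le a\le\theta-2$ and $|t|\le T^{1/3}$ we have
\begin{equation}\label{moments}
 \E|Z_{\le a}(it)|^2\lesssim1,\qquad\E|M_{\le a}(it)|^2\le A'a^{1.2},
\end{equation}
and the same bounds, times $a^2$, for the $t$-derivatives. Take $a=A+3$. By Sobolev's inequality on unit intervals and Chebyshev's inequality, outside a set of $\PP$-measure $\ve$ we have
\[
 |Z_{\le a}(it)|+|M_{\le a}(it)|\le A'(1+|t|)\qquad(|t|\le T^{1/3}).
\]

All degrees in $M-1$ exceed $C^{y_0}$. So in degrees up to $C^a$ the series $E=Z/M$ agrees with $Z_{\le a}\sum_{j\le aA}(1-M_{\le a})^j$. By Fourier inversion, $E_{\le a-1}(it)$ and its derivative are at most $A'(1+|t|)^{A'}$ for $|t|\le T^{1/4}$. Since $\cL$ is entire of conductor at most $C^{a-3}$, a contour shift to the left shows that $E-E_{\le a-1}$ is negligible near this segment.

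Now suppose in addition that $L(\frac12,\pi)=0$. Then $E(0)=0$, so $|E(it)/t|\le A'(1+|t|)^{A'}$ for $|t|\le T^{1/4}$. Put $\phi(u)=\chi(u/\theta-\frac14)$. Then
\[
 Z_\phi=\frac1{2\pi i}\int_{(1)}E(z)M_{\le\theta/2}(z)\hat\chi_{1/4}(\theta z)\frac{dz}z,
\]
and the integrand has no pole at $z=0$. Moving to the imaginary axis gives
\[
 |Z_\phi|\le A'\int_{|t|\le T^{1/4}}(1+|t|)^{A'}|M_{\le\theta/2}(it)\hat\chi_{1/4}(i\theta t)|\,dt+o(1).
\]
By \eqref{moments} the right side has mean at most $A'\theta^{-0.4}$. On the other hand $\E|Z_\phi-1|^2\lesssim\ve^2$. The lemma follows from Markov's inequality.
\end{proof}

\subsection{No strong exceptional zero}
We choose constants $\Delta$, $\theta_0$ and $\eta$ in this order, and distinguish three cases according to the number $\delta$ attached to $\Pi_{\theta_0}$. In the first two cases we put $\nu=f_K-x$ and
\[
 S=\Exp(-X[\nu1_{q\le C^y}]),\qquad e^{-B/4}\le\ve .
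\]
By Lemma \ref{short}, the hypothesis on $Z$ in Lemma \ref{detect} follows from
\begin{equation}\label{small}
 \sum_{C^y<q\le C^\theta}\frac{|\nu(q)|^2}{kq}\lesssim\ve^2 .
\end{equation}
The hypothesis on $x$ follows from $|x|^2\le1.2|f_K|^2+6|\nu|^2$, Lemma \ref{xlemma}(ii) and \eqref{pnt}, because $\mathbf f^t\bG_0\mathbf f\le1+Ke^{-2\delta u}$.

\smallskip
\emph{Case I: $\delta\ge\Delta$.}
Take $K=1$, and let $y$ be a small absolute multiple of $1/B$. Apply Lemma \ref{wlemma} with $\ve'=\min(y,\ve^2)$ and with $\kappa$ so large that $\int_y^\infty e^{-2\kappa u}du/u\le\ve^2$. This determines $w$, and then some $y_0\le y$. Choose $\Delta\ge1/y_0$ with $\int_{y_0}^\infty e^{-2\Delta u}du/u\le\ve'$.

Lemma \ref{xlemma}(ii) gives \eqref{small}. It also gives \eqref{bcond} for $\nu1_{q\le C^y}$ with an absolute constant, so $S$ has length at most $C^{1/100}$. Lemma \ref{detect} now applies with $A$ depending only on $\ve$. We put $\theta_0=\theta(A,\ve)$.

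\smallskip
\emph{Case II: $\eta\le\delta<\Delta$.}
Here $\eta=\eta(\ve,\theta_0)\le1$ is fixed in \S\ref{caseIII}. For large $n$ the pair $(\tau,\beta)$ remains exceptional for $\Pi_\theta$, for any fixed $\theta\ge\theta_0$. Take $\ve'=\ve^2\eta$ and an even $K\ge\kappa_0(\ve')/\eta$. Apply Lemma \ref{wlemma} with $\kappa=K\delta$. As $\kappa$ lies in a compact interval, finitely many $w$ suffice.

Take $y=y_0$ small enough for these $w$. Then Lemma \ref{xlemma}(ii) gives \eqref{small}. For $q\le C^y$ we have $\nu=f_K$, so \eqref{mertens} gives \eqref{bcond} with a constant $\lesssim K^2$. After decreasing $y$, the length of $S$ is at most $C^{1/100}$. All these choices, and the bound for the conductor of $\cL$, are independent of $\theta$. So Lemma \ref{detect} applies when $\theta$ is large.

\subsection{The contribution of a strong exceptional zero}\label{caseIII}
It remains to treat $\delta<\eta$. We show that $L(\frac12,\pi)L(\frac12,\pi\times\tau)$, after a short mollification, is close to $1$ plus an equidistributed phase. This strategy was developed for Dirichlet $L$-functions by Bui--Pratt--Zaharescu \cite{BPZ} and \v Cech--Matom\"aki \cite{CM}.

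By \cite{OAI}, a real zero $\beta$ of a real primitive Dirichlet $L$-function of conductor $N$ satisfies $(1-\beta)\log N\ge c_6$, with $c_6>0$ absolute. Since $(1-\beta)\log N_\tau\le3\theta_0/n$, the rank of $\tau$ is at least $2$. So $\fc(\tau)=T^\vartheta$ with $2\le\vartheta\lesssim_{\theta_0}1$. Put $\vartheta_1=1$ and $\vartheta_\tau=\vartheta$. For $\sigma\in\{1,\tau\}$ write the functional equation as
\[
 L_\sigma(\alpha):=L\big(\tfrac12+\tfrac\alpha{\log C},\pi\times\sigma\big)=\gamma_\sigma(\alpha)L_\sigma^*(\alpha).
\]

Let $(t_j)$ be the infinitesimal character of $\tau$. Along a subsequence, the polynomials $x\prod_j(iTx+t_j)/(T+|t_j|)$ converge to a polynomial $Q\ne0$ with $Q(0)=0$. Choose $\Omega$ of nearly full measure on which $\prod Q(x_i)\ne0$ and $|Q(x_1)|\ne|Q(x_2)|$. By Stirling's formula, $\gamma_\sigma$ is holomorphic and $\asymp e^{-\vartheta_\sigma\Re\alpha}$ for $\Re\alpha\ll\log C$ and $|\Im\alpha|\le T^{1/2}$. The implied constants are $1+o(1)$ when $\Re\alpha$ is bounded. Larger imaginary parts contribute negligibly to all integrals below.

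Put $J=\lceil1/\ve\rceil$. We choose $B$ large, then $y$ small, then $\eta$ small. Put $X_\sigma=X[a_\sigma1_{q\le C^y}]$, and for $|j|\le J$ put
\[
 S_j=\Exp(jX_1)\Exp(jX_\tau),\qquad R_j=S_j^*S_{-j}.
\]
By \eqref{mertens} we can choose $y$ so that each $S_j$ has length at most $C^{1/200}$. When taking norms we keep only the variables $\fp_q$ with $q\le C^\vartheta$. For bounded $\Re\alpha$ and short $S$, Fourier inversion and $|S^*(it)|=|S(it)|$ give
\begin{equation}\label{mixed}
 \|(DS^*)_{\le a}(\alpha)\|_\ST\lesssim_a\sup_t\|(DS)(it)\|_\ST .
\end{equation}

\emph{Step 1: the two factors.}
Let $S=\Exp(-X_\sigma)$. We claim that for $|b|\le1$, $|\Re\alpha|\le1$ and $|\alpha|\le T^{1/4}$,
\begin{equation}\label{factor}
 \E|L_\sigma(\alpha+b)S(\alpha)|^2+\E|L_\sigma(\alpha+b)S^*(\alpha)|^2\lesssim_{y,\theta_0}1 .
\end{equation}
By the functional equation it suffices to bound the first term. With $a=0.6\vartheta_\sigma$, the product $L_\sigma(\alpha+b)S(\alpha)$ equals
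\[
 \big(L_\sigma(\cdot+b)S\big)_{\le a}(\alpha)-\frac1{2\pi i}\int_{(-1)}\gamma_\sigma(\alpha+b+z)\big(L_\sigma(\cdot-\bar b)S^*\big)^*(\alpha+z)\hat\chi_a(z)\frac{dz}z .
\]
A shift to the left shows that the terms of $L_\sigma(\cdot-\bar b)S^*$ with $u_m\ge\vartheta_\sigma/2$ are negligible, so this series may also be truncated at $a$.

The pair $(a_\sigma(q)q^{-b/\log C},0)$ is $0.85\vartheta_\sigma$-admissible. Indeed, a pole in $|\Im s|\le T$ requires a twist $\sigma\otimes|\det|^{it}$ with $t\ll T$, and such a twist has $\fc\asymp T^{\vartheta_\sigma}$. So both truncations are admissible. Their norms are $\lesssim_{y,\theta_0}1$ by Lemma \ref{short}, \eqref{mertens} and \eqref{mixed}. This proves \eqref{factor}.

\smallskip
\emph{Step 2: the product.}
Put $\gamma=\gamma_1\gamma_\tau$ and $a=0.8\vartheta$. Then
\[
 (L_1L_\tau S_{-1})(0)=\frac1{2\pi i}\int_{(1)}L_1L_\tau S_{-1}\,\hat\chi_a\frac{dz}z-\frac1{2\pi i}\int_{(-1)}\gamma\cdot(L_1L_\tau S_{-1}^*)^*\,\hat\chi_a\frac{dz}z .
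\]
In both integrals replace $L_1L_\tau$ by $\cL(z)=L_1(z)L_\tau(z-\delta)$. By \eqref{factor}, Cauchy's formula in $b$ and Cauchy--Schwarz, the error has mean $\lesssim_{y,\theta_0}\eta$.

We have $\cL=\exp X[f]$ with $f(q)=1+q^{1-\beta}a_\tau(q)$. The function $\zeta(1+s)L(\beta+s,\tau)$ is entire, and twists of $\tau$ are excluded as in Step 1. So $(f,0)$ is $0.85\vartheta$-admissible. By \eqref{pnt},
\[
 \sum_{C^y<q\le C^\vartheta}\frac{|f(q)|^2}{kq}=\int_y^\vartheta(e^{2\delta u}-1)\frac{du}u+o_n(1)\lesssim_{\theta_0}\eta .
\]
By \eqref{mertens}, the function $(f-1-a_\tau)1_{q\le C^y}$ has norm $\lesssim\eta$. Lemma \ref{short} therefore gives
\[
 \|(\cL S_{-1})(it)-1\|_\ST+\|(S_jS_{-j})(it)-1\|_\ST\lesssim_{\theta_0}e^{-B/4}+\sqrt\eta .
\]

The first integral is $(\cL S_{-1})_{\le a}$, which is thus close to $1$. In the second we may truncate $\cL S_{-1}^*$ at $a$, because $1+\vartheta-a\le0.7\vartheta$. By \eqref{mixed} we may then replace it by $S_1S_{-1}^*$. The resulting integrand is $\gamma R_1\hat\chi_a/z$, and a shift to the right leaves only the residue at $0$. Hence
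\begin{equation}\label{lacunary}
 \E\big|(L_1L_\tau S_{-1})(0)-1-\gamma(0)R_1\big|\le\ve/J
\end{equation}
when $B$ is large and $\eta$ is small.

\smallskip
\emph{Step 3: the phase.}
The number $\gamma(0)$ is a function $\gamma_0(\mu)$ of $\mu=\mu_\pi$, of modulus one. For bounded $\mu-\mu_0$, Stirling's formula gives
\[
 \gamma_0(\mu)=\gamma_0(\mu_0)e^{-\langle\mu-\mu_0,\zeta\rangle}+o(1),\qquad\zeta_i=\log|Q(\mu_{0,i}/iT)| .
\]
By the choice of $\Omega$, the vector $\zeta$ is bounded and stays away from the line $\R(1,\dots,1)$. Choose $h_0$ with Fourier transform supported in so small a ball that the functions $h_0(\mu)e^{-j\langle\mu,\zeta\rangle}$, $0\le j<J$, are orthonormal.

Use these functions in \eqref{test}, and apply \eqref{bessel} with $D_j=(-\gamma_0(\mu_0))^jR_j$. The Plancherel density is constant up to a factor $1+o(1)$ on bounded sets around $\mu_0$, so the cross terms are of lower order. Integrating over $\mu_0$ as in \S\ref{diag} gives
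\begin{equation}\label{fejer}
 \E\Big|\sum_{0\le j<J}(-\gamma(0))^jR_j\Big|^2\lesssim\sum_{0\le j<J}\|S_jS_{-j}\|_\ST^2+o(1)\lesssim J .
\end{equation}

By Chebyshev's inequality, outside a set of measure $\lesssim J^2/B^2$ the $i$-th blocks of $X_1$ and $X_\tau$ are at most $l_i/8J$ in modulus, for every $i$. Then \eqref{taylor} shows that $R_j$ differs from $e^{-2ij\Im(X_1+X_\tau)}$ by $\lesssim e^{-B/2}$. By \eqref{lacunary}, outside a further set of measure $\lesssim\ve$, the vanishing of $L(\frac12,\pi)$ forces $|1+\gamma(0)R_1|\le1/10J$. The sum in \eqref{fejer} then has modulus at least $J/2$, which happens on a set of measure $\lesssim1/J$. This proves \eqref{goal}, and with it Proposition \ref{harm}. \qed

\section{Removing the harmonic weights}\label{weights}

In this section $n\ge100$, the set $\Omega$ has nearly full measure, and the constants in $\lesssim$ are absolute.

\subsection{The mean square of the coefficients}

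\begin{lemma}\label{meansq}
For any set $\mathcal S$ of indices $\bl$ of degree at most $T^{n^2/100}$ we have
\[
 \E\sum_{\bl\in\mathcal S}\frac{|s_\bl|^2}{\deg\bl}\lesssim\sum_{\bl\in\mathcal S}\frac1{\deg\bl}+o(1).
\]
\end{lemma}

\begin{proof}
Removing columns of height $n$ does not change $s_\bl(\pi)$ and divides the degree by some $d^n$. So we may assume that all $\lambda_n(p)$ vanish. Restrict to $\deg\bl\asymp K$.

Unfold $\langle\phi_\pi,s_\bl\mathcal P_h\rangle$ to the space of pairs $(\Lambda,\pm v)$ with $v$ primitive. The functions $s_\bl F$ are orthogonal, have norm $\|W_h\|$, and are supported where $\cov(\Lambda)/|v|^n\asymp T^{n(n-1)/2}/K$. Let $\mathfrak B$ be the part of this set where $\fm_2\le|v|$. Its complement injects into the space of lattices. By Bessel's inequality in $\bl$,
\[
 \sum_\bl|\langle\phi_\pi,s_\bl F\rangle|^2\le2\sum_\bl|\langle\phi_\pi,1_{\mathfrak B^c}s_\bl F\rangle|^2+2\|W_h\|^2\int_{\mathfrak B}|\phi_\pi|^2 .
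\]
Integrate over $y\in\mathcal Y$ and over $\|\mu_0-\mu_\pi\|\le R_0$, and sum over $\pi$. By Bessel's inequality in $\pi$, the first term gives the main term, as in \S\ref{diag}. Since $\int\|W_h\|^2dm\ll T^{n(n-1)/2}\asymp T^{1-n}N(T)$, it suffices to prove
\begin{equation}\label{bad}
 \sum_{\pi\in\cF(T)}\int_{\mathfrak B}|\phi_\pi|^2\ll KT^{n/4+1}.
\end{equation}

Apply the pre-trace inequality with a kernel supported within distance $1/T$ of the origin. It gives
\[
 \sum_\pi|\phi_\pi(\Lambda)|^2\ll T^{\frac{n(n+1)}2-1}\prod_{i<j}\Big(1+\frac{\fm_j}{T\fm_i}\Big).
\]
Indeed, in a reduced basis the contributing matrices are block triangular, with boundedly many possible diagonal blocks. Two with the same diagonal blocks differ by a unipotent within $O(1/T)$ of the identity, and the product counts these.

A dyadic box for the ratios $\fm_{i+1}/\fm_i$ has volume $\ll\prod_{i<j}\fm_i/\fm_j$. So it carries total mass $\ll T^{n-1}\prod_{i<j}(1+T\fm_i/\fm_j)$. Put $z_i=T\fm_i/\fm_{i+1}\le T$. By cuspidality and integration by parts we may assume $z_i\ge T^{-o(1)}$. With $w=|v|/\fm_2\ge1$ we have
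\[
 K\asymp(|v|/\fm_1)^n\prod_iz_i^{n-i}=w^nT^nz_1^{-1}\prod_{i\ge2}z_i^{n-i}.
\]
If $\fm_j\le T\fm_1$, then $K\ge T^{(j-2)(n-j+1)-o(1)}$. This is false for $j=\lceil n/4\rceil$, so at most $n/4$ indices $j$ have this property. The mass of the box is therefore at most $T^{n-1+o(1)}z_1^{n/4}\prod_{i\ge2}z_i^{n-i}$. Each lattice in it has $\ll w^nT/z_1$ vectors $v$ of the given size. The product is at most $KT^{n/4+o(1)}$, and \eqref{bad} follows.
\end{proof}

\subsection{Proof of Proposition \ref{tight}}
Put $\mathcal X=T^{n^2}$ and $\eta=1/\log\mathcal X$. Integrating \eqref{mertens} from $0$ to $\eta$ gives $\cN_\pi\lesssim\eta L(1+\eta,\pi\times\tilde\pi)$. Using \eqref{mertens} once more, we get
\[
 \cN_\pi\lesssim\exp\sum_{q\le\mathcal X}\frac{|a_\pi(q)|^2-1}{kq},\qquad
 V_i:=\frac1{\log2}\sum_{2^{-i-1}<\eta\log q\le2^{-i}}\frac{|a_\pi(q)|^2}{kq}\lesssim2^i .
\]
Take $i_1$ large in terms of $n$, and let $S_\pi$ be the part of the first sum with $\eta\log q\le2^{-i_1}$. Then
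\[
 \cN_\pi\lesssim\exp\Big(S_\pi+\sum_{7\le i<i_1}(V_i-1)^+\Big).
\]

Let $7\le i<i_1$ and $j=2^{i-7}$, and expand $V_i^j$ as a sum over $m\le\mathcal X^{1/128}$. The coefficient of $1/m$ is at most $j!(\log2)^{-j}$ times the $m$-th coefficient of $L(s,\pi\times\tilde\pi)$, which is $\sum_{\deg\bl=m}|s_\bl(\pi)|^2$. Apply Lemma \ref{meansq}. The integers $m$ that are not squarefree contribute $o(1)$, and Mertens' theorem gives $\E V_i^j\lesssim1$. So if we define $W$ by
\[
 e^W=e^3+\max_{7\le i<i_1}2^{-i}V_i^{2^{i-7}},
\]
then $\E e^W\lesssim1$.

Use $V_i\lesssim2^i$ when $2^i\le1024\,W/\log W$, and $V_i\le\exp(128(W+i)2^{-i})$ otherwise. This gives $\sum_i(V_i-1)^+\lesssim W/\log W$. Hence $\cN_\pi\lesssim e^{S_\pi+W/2}$, and
\[
 \frac1{N(T)}\sum_{\mu_\pi\in iT\Omega}\cN_\pi e^{-2S_\pi}=\E\big(\cN_\pi^2e^{-2S_\pi}\big)\lesssim\E e^W\lesssim1 .
\]
It remains to bound $S_\pi$ from above, independently of $n$, outside a set of small natural density.

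By the theorem of Matz--Templier and the choice of $i_1$, the primes $p>p_0$ contribute a term to $S_\pi$ whose mean square is $O_n(1/p_0)+o(1)$. This is small for a suitable $p_0=p_0(n,\ve)$. The remaining part converges in distribution to $\sum_{p\le p_0}\log((1-p^{-1})L_p)$ under the Plancherel measures, where
\[
 L_p=\exp\sum_k\frac{|\fp_{p^k}|^2}{kp^k}.
\]
By Macdonald's formula, the Plancherel measure at $p$ is proportional to $L_p$ times Haar measure. Since $L_p$ is invariant under scalars, we may integrate over $U(n)$. There the moments of the $|\fp_q|^2$ are at most the Gaussian ones. So $\int L_p^{3/2}\le\prod_k(1-\frac32p^{-k})^{-1}$, while $\int L_p\ge1+p^{-1}$.

The Plancherel mean of $((1-p^{-1})L_p)^{1/2}$ is therefore at most $1+Ap^{-2}$, with $A$ absolute. The product over $p$ converges, and Markov's inequality gives the required bound for $S_\pi$. This proves Proposition \ref{tight}. \qed

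\end{document}
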